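\documentclass[a4paper,12pt,DIV=14,toc=bibliography,parskip=half-,abstract=true]{scrartcl}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title{Brakke Regularity for All Level Sets of the Allen--Cahn Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Brakke type regularity theorem for the parabolic Allen--Cahn equation whose estimates depend neither on $\e$ nor on the level. If the energy lies near a hyperplane and is less than that of two layers, then in a neighbourhood of fixed size all level sets, including those exponentially close to the wells, are graphs with uniformly bounded derivatives of every order. The energy threshold is optimal, and no sign is imposed on the discrepancy. The proof uses no monotonicity formula and applies to every smooth uniformly convex anisotropy. We also obtain a gap theorem for ancient solutions. As an application, we show that the level sets converge smoothly up to the cut locus of a regular limit interface, and no further.
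\end{abstract}

\tableofcontents

\section{Introduction}

We study the $\e$-parabolic Allen--Cahn equation in $\R^{n+1}$, $n\geq1$,
\begin{align}\label{AC}
\partial_tu^\e=\dv DH(\nabla u^\e)-\frac1{\e^2}W'(u^\e),\qquad H=\tfrac12F^2,\qquad -1<u^\e<1 .
\end{align}
The potential $W\in C^\infty([-1,1])$ is positive in $(-1,1)$, and $W(\pm1)=W'(\pm1)=0<W''(\pm1)$. The surface tension $F$ is positively $1$-homogeneous. Away from the origin it is smooth and positive, with $D^2H$ positive definite. It need not be even. The main case is $F(p)=|p|$, where the diffusion term is $\Delta u^\e$. Let $g$ be the profile given by $g'=\sqrt{2W(g)}$, $g(0)=0$, and let $\alpha=\int_\R(g')^2$. The normalised energy measure and the distance type function of a solution are
\begin{align*}
d\mu^\e=\frac1\alpha\left(\e H(\nabla u^\e)+\frac{W(u^\e)}\e\right)dx\,dt,\qquad z^\e=\e g^{-1}(u^\e).
\end{align*}
A flat layer with unit normal $\nu$ has energy $F(\nu)$ per unit area.

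For $F(p)=|p|$, Ilmanen \cite{Ilm} proved that the energy measures subconverge, as $\e\to0$, to a mean curvature flow in the sense of Brakke \cite{Bra}. Soner \cite{Son} treated more general data, and Tonegawa \cite{Ton} showed that the limit is integral. For anisotropic $F$ we refer to \cite{AGHMS,LSU}.

One would like the level sets to be regular uniformly in $\e$. For the stationary equation, first order estimates are due to Caffarelli--C\'ordoba \cite{CC} and K.~Wang \cite{Wan}, and second order estimates to Wang--Wei \cite{WW}. The work closest to ours is that of Nguyen and S.~Wang \cite{NW,NW2}. Their main theorem \cite[Theorem 1.1]{NW} concerns $F(p)=|p|$. It assumes that the discrepancy $\e|\nabla u^\e|^2/2-W(u^\e)/\e$ is non-positive, and that the energy in a parabolic cylinder is at most $1+\tau_0$ times that of one layer, with $\tau_0$ small. It asserts $C^{2,\alpha}$ bounds for the sets $\{u^\e=s\}$ with $|s|<1-b$, with constants depending on $b$. An-Lacroix and Tashiro \cite{AT} have since obtained second order estimates for a free boundary version of the equation, and they ask for a Brakke type theorem for Allen--Cahn equations in full generality.

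The levels $|s|<1-b$ fill only a strip of width $O(\e)$. Our main theorem covers the whole range of levels, in a neighbourhood that does not shrink with $\e$. We write $P_r=B_r\times(-r^2,0]$, and $\hat P_r$ for the corresponding cylinder in $\R^n\times\R$. The volume of the unit $n$-ball is $\omega_n$.

\begin{theorem}\label{Main}
For every $\tau\in(0,1)$ there are $\delta_0,r_0>0$ and $K_1,K_2,\dots$, depending only on $n,F,W,\tau$, with the following property. Let $u^\e$ solve \eqref{AC} in $P_1$, with $\e\le\delta_0$ and $1-|u^\e(0,0)|\ge e^{-\delta_0/\e}$. Suppose that
\begin{align}
\mu^\e(P_1)&\le(1-\tau)\big(F(e_{n+1})+F(-e_{n+1})\big)\omega_n,\label{Mass}\\
\int_{P_1}x_{n+1}^2\,d\mu^\e&\le\delta_0.\label{Height}
\end{align}
Then $\partial_{n+1}u^\e\neq0$ throughout $P_{r_0}$. For every $s\in(-1,1)$, the set $\{u^\e=s\}\cap P_{r_0}$ is either empty or the part in $P_{r_0}$ of a graph $x_{n+1}=h^{\e,s}(x_1,\dots,x_n,t)$, with
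\begin{align*}
\|h^{\e,s}\|_{C^k(\hat P_{r_0})}\le K_k\qquad\text{for all }k\geq 1.
\end{align*}
Moreover $|\nabla^2z^\e|+|\partial_tz^\e|+\e^{-1}|F(\nabla z^\e)-1|\le K_2$ in $P_{r_0}$.
\end{theorem}

\begin{remark}
Nothing is assumed on the discrepancy, and the estimates hold up to the final time. For $F(p)=|p|$, condition \eqref{Mass} allows any $\tau_0<1$. This is optimal: the theorem fails at $\tau=0$ for every $F$ and $W$. Some hypothesis such as \eqref{Height} is also necessary. A sphere that disappears at the origin satisfies \eqref{Mass}, and it satisfies the unweighted energy bound of \cite[Theorem 1.1]{NW} as well, so that statement too needs a further hypothesis. Both examples are in the Appendix.
\end{remark}

In the isotropic case \eqref{Height} can be dropped if the energy is given a Gaussian weight. Let $\Lambda_n$ be the infimum of $(4\pi)^{-n/2}\int_\Sigma e^{-|x|^2/4}d\mathcal H^n$ over all non-empty reduced boundaries $\Sigma\subset\R^{n+1}$, other than hyperplanes, that are self-shrinkers in the varifold sense. By the regularity theorems of Allard and Brakke, $\Lambda_n>1$. Also $\Lambda_n\le\lambda(\mathbb S^n)<2$, where $\lambda(\mathbb S^n)$ is the value for the round shrinker.

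\begin{theorem}\label{Gauss}
Let $F(p)=|p|$, let $W'$ have only one zero in $(-1,1)$, and let $\Lambda<\Lambda_n$. There are $R_0,\delta_0>0$ with the following property. Let $u^\e$ solve \eqref{AC} in $B_{R_0}\times(-1,0]$, with $\e\le\delta_0$, $1-|u^\e(0,0)|\ge e^{-\delta_0/\e}$ and
\begin{align}\label{GaussHyp}
\int_{B_{R_0}\times(-1,0)}(4\pi|t|)^{-n/2}e^{-|x|^2/4|t|}\,d\mu^\e\le\Lambda .
\end{align}
Then, after a rotation, the conclusions of Theorem \ref{Main} hold, with constants depending only on $n,W,\Lambda$.
\end{theorem}

This fails for $\Lambda>\lambda(\mathbb S^n)$. We have $\Lambda_1=\lambda(\mathbb S^1)$, and $\Lambda_2=\lambda(\mathbb S^2)=4/e$ by Bernstein--Wang \cite{BW}, so the threshold is optimal for $n\le2$. For $n\ge3$ the equality $\Lambda_n=\lambda(\mathbb S^n)$ is a form of a conjecture in \cite{CIMW}, which we do not address.

The corresponding gap theorem holds for ancient solutions.

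\begin{theorem}\label{Gap}
Let $u^\e$ solve \eqref{AC} in $\R^{n+1}\times(-\infty,0]$. Suppose that for some $R_j\to\infty$ the rescalings $u^\e(R_jx,R_j^2t)$ satisfy one of the following:
\begin{enumerate}[(i)]
\item \eqref{Mass} holds with a fixed $\tau>0$, and the integral in \eqref{Height} tends to $0$;
\item $F,W,\Lambda$ are as in Theorem \ref{Gauss}, and \eqref{GaussHyp} holds with $R_0=\infty$.
\end{enumerate}
Then $u^\e=g((x\cdot e+s_0)/\e)$ for some $s_0\in\R$ and some $e$ with $F(e)=1$.
\end{theorem}

As an application we determine how far from the interface the regularity extends. Let $u_j$ solve \eqref{AC} in $\R^{n+1}\times(0,T)$, with $\e_j\to0$. Suppose that $\mu_j\to\mu$ as Radon measures and that $u_j$ converges in $L^1_{loc}$. Off $\Gamma=\spt\mu$ the limit is locally equal to $1$ or to $-1$. By symmetry we consider the open set $\mathcal U$ where it is $1$. On $\mathcal U$ put
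\begin{align*}
d(x,t)=\inf\{F^\circ(x-x'):(x',t)\in\Gamma\},\qquad F^\circ(x)=\max\{x\cdot p:F(p)\le1\}.
\end{align*}
We call a point of $\Gamma$ \emph{regular} if some parabolic blow-up of $\mu$ at that point is a static plane $F(\nu)\,\mathcal H^n\llcorner\nu^\perp\,dt$, $t\in\R$.

\begin{theorem}\label{Cut}
Let $(x_2,t_0)\in\mathcal U$, and suppose that $d(x_2,t_0)$ is attained at a regular point $(x_1,t_0)$.
\begin{enumerate}[(i)]
\item Let $x_0$ lie in the open segment from $x_1$ to $x_2$. In a neighbourhood of $(x_0,t_0)$, we have $z_j\to d$ and $\nabla z_j\to\nabla d$ uniformly, the normals $\nabla u_j/|\nabla u_j|$ are uniformly Lipschitz for large $j$, and $\{z_j=s\}\to\{d=s\}$ in $C^\infty$, uniformly in $s$.
\item If $d(x_2,t_0)$ is attained at a second regular point, then along no subsequence are the normals at time $t_0$ defined and uniformly Lipschitz in a neighbourhood of $x_2$.
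\end{enumerate}
\end{theorem}

The cut locus of a smooth closed hypersurface is the closure of the set of points with two nearest points; see \cite{LN}. So for a smooth closed limit flow of multiplicity one, the region of uniform regularity is exactly the complement of the cut locus.

The scheme of excess decay, gap theorem and higher regularity follows \cite{Bra,KT,Wan,NW}. Our excess is the relative energy of \cite{FLS,LSU}, taken with respect to a plane. The local gradient bound adapts Modica's argument \cite{Mod}, with a concave correction as in \cite{HT}; see \cite{DP} for an anisotropic stationary version. In place of monotonicity we use Allard's strong constancy lemma \cite{All}, which we prove as in \cite{DDG}. For recent progress on anisotropic varifolds see \cite{DFT}. The point selection in section \ref{sec_Reg} is White's \cite{Whi}. Theorem \ref{Cut} is in the spirit of the vanishing viscosity expansions of Fleming--Souganidis \cite{FS}.

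Section \ref{sec_Pre} sets up notation, and section \ref{sec_State} states the excess decay and outlines the argument. Sections \ref{sec_Brakke} and \ref{sec_Energy} contain the pointwise and integral estimates, from which the excess decay is proved in section \ref{sec_Decay}. Theorem \ref{Gap} is proved in section \ref{sec_Gap}, Theorems \ref{Main} and \ref{Gauss} in section \ref{sec_Reg}, and Theorem \ref{Cut} in section \ref{sec_Cut}.

\section{Preliminaries and notations}\label{sec_Pre}

We drop the superscript $\e$, and write $X=(x,t)$ and $P_r(X)=X+P_r$. Constants $C,c>0$ depend on $n,F,W$ unless we say otherwise. Rescaling from $P_r$ to $P_1$ replaces $\e$ by $\e/r$ and $z$ by $r^{-1}z(rx,r^2t)$. The function $H$ is $C^{1,1}$ and uniformly convex, and
\begin{align*}
DF(p)\cdot q\le F(q),\qquad F^\circ(DF(p))=F(DF^\circ(x))=1,\qquad D^2H(p)p=DH(p).
\end{align*}
The function $-u$ solves \eqref{AC} with $F(-\,\cdot)$ and $W(-\,\cdot)$, and its distance type function is $-z$. This is what we mean by \emph{symmetry}.

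A solution is a continuous weak solution with $\nabla u\in L^2_{loc}$. We use the interior De Giorgi--Nash--Moser and Schauder theories freely; see \cite{Lie}. By difference quotients, $\nabla u$ and $u_t$ are locally H\"older continuous with spatial gradients in $L^2_{loc}$, and $u$ is smooth where $\nabla u\ne0$. Put
\begin{align*}
\rho(s)=\frac{g'(s/\e)^2}{\alpha\e},\qquad\Phi(s)=\int_{-\infty}^s\rho,\qquad a(s)=-\frac{\rho'(s)}{2\rho(s)}=-\frac1\e(\sqrt{2W})'(g(s/\e)).
\end{align*}
Thus $\rho$ is a probability density. The function $\sqrt{2W}$ is smooth on $[-1,1]$, with simple zeros at $\pm1$. So for a constant $L\geq1$, fixed from now on,
\begin{equation}\label{Profile}
\begin{gathered}
ce^{-C|s|/\e}\le\e\rho(s)\le Ce^{-c|s|/\e},\qquad\min(\Phi,1-\Phi)\le C\e\rho,\qquad|a|\le C/\e,\\
|a^{(k)}(s)|\le C_k\e^{-1-k}e^{-c|s|/\e}\quad(k\ge1),\qquad \sgn(s)\,a(s)\ge c/\e\quad\text{for }|s|\ge L\e .
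\end{gathered}
\end{equation}
In particular, $\rho$ changes by a bounded factor on intervals of length $\e$.

When arguments are omitted, $\rho,\Phi,a$ are evaluated at $z$, and functions of $p$ at $\nabla z$. Then $d\mu=\rho\,(H+\frac12)\,dx\,dt$, and \eqref{AC} reads
\begin{align}\label{zEq}
z_t=\dv DH(\nabla z)+a(z)\big(1-F(\nabla z)^2\big).
\end{align}
Differentiating gives, in the weak sense,
\begin{align}\label{zLin}
\cL_0z_i=a'(1-F^2)z_i,\qquad\text{where}\quad \cL_0\varphi=\varphi_t-\dv(D^2H\,\nabla\varphi)+2a\,DH\cdot\nabla\varphi .
\end{align}
Here $z_i=\partial_iz$, and we set $D^2H(0)=I$. For $e\in\R^{n+1}$ with $F(e)=1$, the \emph{excess} is
\begin{align*}
E(P_r(X);e)=r^{-n-2}\iint_{P_r(X)}\rho(z)\,|\nabla z-e|^2\,dx\,dt .
\end{align*}

\begin{lemma}\label{Micro}
If $F(\nabla z)\le2$ in $P_{2\e}(X)$, then $z$ has oscillation at most $C\e$ on $P_\e(X)$. After rescaling $P_\e(X)$ to $P_1$, the gradient $\nabla z$ has a uniformly bounded H\"older norm.
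\end{lemma}
\begin{proof}
Testing \eqref{zEq} with a mollifier of radius $\e$ shows that the mollification of $z$ has time derivative at most $C/\e$ in absolute value. This gives the first statement. The second is the De Giorgi--Nash estimate for \eqref{zLin}.
\end{proof}

\section{Statement of Excess Decay}\label{sec_State}

\begin{theorem}[Excess Decay]\label{Decay}
There are $\theta,\delta_1\in(0,\frac14)$ with the following property. Let $u$ be a solution in $P_1$ such that $\e$, $|z(0,0)|$ and $E(P_1;e)$ are at most $\delta_1$. Then there is $e'$ with $F(e')=1$ and
\begin{align*}
E(P_\theta;e')\le\theta\,E(P_1;e),\qquad|e'-e|^2\le C\,E(P_1;e).
\end{align*}
\end{theorem}

\begin{remark}
The decay estimates in \cite{Wan,NW} require the excess to be large compared with $\e^2$. We avoid this by measuring height with $w=z-x\cdot e$, which vanishes identically on the flat solution.
\end{remark}

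Iteration gives the following.

\begin{corollary}\label{Iterate}
Let $u$ be a solution in $P_R(X)$ with $E_0=E(P_R(X);e)\le\delta_1$. For $(\e+|z(X)|)/\delta_1\le r\le R$ there is $e_r$ with $F(e_r)=1$, $E(P_r(X);e_r)\le C(r/R)E_0$ and $|e_r-e|^2\le CE_0$.
\end{corollary}

The proof of Theorem \ref{Main} has four parts.
\begin{enumerate}[(i)]
\item Every local solution satisfies $F(\nabla z)\le1$ near the interface, up to an exponentially small error. Together with a clearing-out lemma, this turns small excess into uniform smallness of $w$.
\item The stress-energy tensor controls the distance of $\nabla z$ from $e$ or from the reversed normal. Slicing and the constancy lemma bound the reversed sheets. This gives a Caccioppoli inequality, and it shows that \eqref{Mass} and \eqref{Height} force small excess.
\item After normalisation, $w$ converges to a solution of a heat equation. This proves Theorem \ref{Decay}.
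\item We take $z$ as a coordinate. For $|z|\le L\e$, energy estimates gain derivatives. For $|z|\ge L\e$ the equation behaves like a transport equation, and the maximum principle carries the bounds outward without loss of derivatives.
\end{enumerate}

\section{Brakke's Equality and the Discrepancy}\label{sec_Brakke}

\subsection{Conservation laws}

For $\ell\in\R^{n+1}$ put $Q_\ell(p)=H(p)+\frac12-\ell\cdot p$. Equation \eqref{zEq} is equivalent to $\rho z_t=\dv(\rho DQ_\ell)-\rho'Q_\ell$. Multiplying by $z_t$ and by $z_i$ gives
\begin{align}\label{Noether}
\partial_t(\rho Q_\ell)=\dv(\rho z_tDQ_\ell)-\rho z_t^2,\qquad\partial_i(\rho Q_\ell)=\dv(\rho z_iDQ_\ell)-\rho z_tz_i .
\end{align}
For $\varphi$ compactly supported in space, the first identity yields
\begin{align}\label{EnergyIneq}
\frac d{dt}\int\varphi^2\rho Q_\ell+\frac12\int\varphi^2\rho z_t^2\le\int(\varphi^2)_t\,\rho Q_\ell+2\int\rho\,(DQ_\ell\cdot\nabla\varphi)^2 .
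\end{align}

Given $e$ with $F(e)=1$, define
\begin{gather*}
\beta=F(-e),\qquad e_+=e,\qquad e_-=-e/\beta,\qquad\ell_\pm=DF(\pm e),\qquad v=\frac{\ell_+-\ell_-}{1+\beta},\\
Q_\pm=Q_{\ell_\pm},\qquad Q_*=\min(Q_+,Q_-).
\end{gather*}
We have $Q_\pm(p)=H(p)-H(e_\pm)-DH(e_\pm)\cdot(p-e_\pm)$, which is comparable to $|p-e_\pm|^2$. Hence $|DQ_\ell|^2\le CQ_\ell$ for $\ell=0$ and for $\ell=\ell_\pm$. For these $\ell$, \eqref{EnergyIneq} bounds $\sup_t\int\rho Q_\ell+\iint\rho z_t^2$ on a cylinder by $C\iint\rho Q_\ell$ on a larger one.

Since $v\cdot e=1$, we may use the coordinates
\begin{align*}
x=y+\sigma v,\qquad y\in e^\perp,\quad\sigma=x\cdot e,\qquad dy\,d\sigma=|e|\,dx .
\end{align*}
We write $\mathcal C_r=\{|y|<r,\ |\sigma|<r,\ -r^2<t\le0\}$. Note that $|\nabla_yz|^2\le CQ_*$. With $\ell=\frac12(\ell_++\ell_-)$, the second identity in \eqref{Noether} gives
\begin{align}\label{Vertical}
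\dv(\rho J)=\rho z_tz_\sigma,\qquad J(p)=(v\cdot p)DQ_\ell(p)-Q_\ell(p)v .
\end{align}

\begin{lemma}\label{Algebra}
We have $J(e)=0$, $DJ(e)=D^2H(e)$, and
\begin{align*}
-J(p)\cdot e&\ge Q_*-C(F^2-1)_+&&\text{for all }p,\\
J(p)\cdot(p-e)&\ge Q_*-C(F-1)_+Q_+&&\text{if }F(p)\le2 .
\end{align*}
\end{lemma}
\begin{proof}
The first two statements follow from $Q_\ell(e)=\frac{1+\beta}2$ and $DQ_\ell(e)=\frac{1+\beta}2v$. Next, $Q_\ell=\frac12(Q_++Q_-)$, $(1+\beta)v\cdot p=Q_--Q_+$ and $J\cdot p=\frac12(v\cdot p)(F^2-1)$. Therefore $-J\cdot e$ and $J\cdot(p-e)$ both have the form $\frac{1-k}2Q_++\frac{1+k}2Q_-$, where $k$ is respectively
\begin{align*}
k_1=\frac{1-\beta-2DH(p)\cdot e}{1+\beta},\qquad k_2=k_1+\frac{F^2-1}{1+\beta}.
\end{align*}
From $-\beta F\le DH(p)\cdot e\le F$ we get $|k_1|\le1+C(F-1)_+$ and $k_2\ge-1+\frac{(1-F)^2}{1+\beta}$. If $F\le2$ we also get $k_2\le1+C(F-1)_+$. Since $|Q_+-Q_-|\le CF$, both inequalities follow.
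\end{proof}

\subsection{A local Modica inequality}

\begin{lemma}\label{Modica}
There is $c_0>0$ with the following property. Let $u$ be a solution in $B_R(x_0)\times(t_0-R\e,t_0]$, with $\e\le c_0R$. Then at $X_0=(x_0,t_0)$ we have
\begin{align*}
\e\rho\,(F^2-1)\le e^{-c_0R/\e},\qquad\text{and}\qquad F(\nabla z)\le1+e^{-c_0R/\e}\quad\text{if }|z|\le c_0R .
\end{align*}
If $u$ is a solution in $P_{2R}(X_0)$, $|z(X_0)|\le c_0R/2$ and $\e/R$ is small, then $F(\nabla z)\le2$ in $P_{2\e}(X_0)$.
\end{lemma}
\begin{proof}
Take $\e=1$ and $X_0=0$. In this proof $F$, $DH$ and $A=D^2H$ are evaluated at $\nabla u$. The discrepancy is $\xi=H(\nabla u)-W(u)=\frac\alpha2\rho\,(F(\nabla z)^2-1)$.

Let $G(u)=\cosh K-\cosh(Ku)$. Near $\pm1$ the product $W'G'$ is positive and comparable to $G$, and everywhere $|G'|\le|G''|/K$. So we can fix $K$ such that
\begin{align*}
W'G'-2WG''\ge cG,\qquad (G')^2-2GG''\ge c\qquad\text{on }[-1,1].
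\end{align*}
Also $W$ is comparable to $G^2$, and $|W'|\le CG$. With $r=R/2$ and a small $\kappa>0$, define on $B_r\times(-r,0]$
\begin{align*}
\psi=\sinh^{-2}\!\big(\kappa r^{-2}(r^2-|x|^2)(r+t)\big).
\end{align*}
Then $|\nabla\psi|\le C\kappa\psi(1+\psi)^{1/2}$ and $|\psi_t|+|\nabla^2\psi|\le C\kappa\psi(1+\psi)$, and $\psi\to\infty$ at the parabolic boundary.

We claim that $\xi<G(u)\psi$. If not, consider a point where equality first holds. There $F^2=2W+2G\psi$ is comparable to $G(G+\psi)>0$, so $u$ is smooth nearby. Put $\cL=\partial_t-\dv(A\nabla\,\cdot\,)$ and $T=A^{1/2}\nabla^2u\,A^{1/2}$. The vector $\nu=A^{1/2}\nabla u/F$ has unit length. Let $T'$ be the restriction of the form $T$ to $\nu^\perp$. Differentiation gives
\begin{align*}
\cL\xi=(W')^2-|T|^2,\qquad DH\cdot\nabla\xi=F^2(T_{\nu\nu}-W'),\qquad\cL G(u)=-G'W'-G''F^2 .
\end{align*}
By homogeneity $H_{ijk}u_k=0$, so $|\partial_iA_{ij}|=|H_{ijk}u_{ik}|\le C|T'|/F$. Since $\nabla\xi=\nabla(G\psi)$ at our point,
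\begin{align*}
T_{\nu\nu}=W'+G'\psi+O(G|\nabla\psi|/F).
\end{align*}
Using $|T|^2\ge T_{\nu\nu}^2+|T'|^2$, we obtain
\begin{align*}
0\le\cL(\xi-G\psi)\le{}&-\psi\big(W'G'-G''F^2+(G')^2\psi\big)-|T'|^2\\
&+C\frac{G|\nabla\psi|}F\big(G+\psi+|T'|\big)+CF|\nabla\psi|+CG\big(|\psi_t|+|\nabla^2\psi|\big).
\end{align*}
The first term is at most $-c\psi(G+\psi)$. Since $G(1+\psi)\le C(G+\psi)$, we have $G|\nabla\psi|/F\le C\kappa\psi$, and the second line is at most $|T'|^2+C\kappa\psi(G+\psi)$. For small $\kappa$ this is a contradiction.

Thus $\xi(0,0)\le Ce^{-\kappa R}$, and both inequalities follow from \eqref{Profile}. For the last statement, go backwards in time from $X_0$. As long as $|z|\le c_0R$ the gradient is bounded, so the proof of Lemma \ref{Micro} gives $|z-z(X_0)|\le C\e$. By continuity this holds in all of $P_{2\e}(X_0)$.
\end{proof}

\subsection{Clearing out and flatness}

\begin{lemma}\label{Clearing}
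Let $u_j$ be solutions in $U\times(t_1,t_2]$ with $\e_j\to0$. Let $\varphi(x)$ be Lipschitz, with $\{\varphi>0\}\Subset U$ and $F(\nabla\varphi)\le1-\eta<1$. Suppose that on $\{\varphi>0\}\times(t_1,t_2]$ we have $F(\nabla z_j)\le1+\e_j^2$ wherever $|z_j|\le2\max\varphi$, and
\begin{align*}
\iint\big(\rho(z_j)+1_{\{z_j<0\}}\big)\to0 .
\end{align*}
Then $(\varphi-(z_j)_+)_+\to0$ locally uniformly in $U\times(t_1,t_2]$.
\end{lemma}
\begin{proof}
Choose a smooth $m$ with $m=0$ on $(-\infty,L\e]$, $m'=1$ on $[(L+1)\e,\infty)$ and $0\le m''\le C/\e$. Put $q=(\varphi-m(z))_+$, which is uniformly Lipschitz in $x$. For $k\ge2$ put $I(t)=\int q^{k+1}$. By \eqref{zEq},
\begin{align*}
\frac{I'}{k+1}=\int kq^{k-1}m'DH\cdot(\nabla\varphi-m'\nabla z)+q^k\big(m''F^2-m'a(1-F^2)\big).
\end{align*}
Where $z<(L+1)\e$, the integrand is at most $C_k\rho$. Elsewhere
\begin{align*}
DH\cdot(\nabla\varphi-\nabla z)\le(1-\eta)F-F^2\le-\eta+(1-F^2)_+,
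\end{align*}
so the integrand is at most $q^{k-1}\big(-k\eta+(k-qa)(1-F^2)_++qa(F^2-1)_+\big)$. The middle term is positive only if $q\le Ck\e$, and the last is $O(\e)$. The set $\{0\le z<(L+1)\e\}$ has measure at most $C\int\rho$. Hence
\begin{align*}
I'\le-\frac{\eta k^2}{(\max\varphi)^2}\,I+C_{k,\varphi}\left(\e+\int_{\{\varphi>0\}}\big(\rho+1_{\{z<0\}}\big)\right).
\end{align*}
For $t_3>t_1$ it follows that $\limsup_j\sup_{t\ge t_3}I\le C^ke^{-ck^2}$, with $C,c$ independent of $k$. On the other hand, $I\ge c(\frac12\max_x q)^{k+n+2}$ by the Lipschitz bound. Now let $k\to\infty$.
\end{proof}

We say that $z$ is \emph{$\eta$-flat} in $P_r$, in the direction $e$, if $\e\le\eta r$, $E(P_r;e)\le\eta$, and
\begin{align*}
|z-x\cdot e|\le\eta r,\qquad F(\nabla z)\le1+\eta\qquad\text{in }P_r .
\end{align*}

\begin{lemma}\label{Flat}
There is $r_1>0$ with the following property. For every $\eta>0$ there is $\delta>0$ such that, if $u$ is a solution in $P_1$ and $\e$, $|z(0,0)|$, $E(P_1;e)$ are at most $\delta$, then $z$ is $\eta$-flat in $P_{r_1}$ in the direction $e$.
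\end{lemma}
\begin{proof}
Take a sequence with $\delta\to0$ and $e_j\to e$, and put $U_j=\Phi(z_j)$. Testing $\nabla U_j=\rho e_j+\rho(\nabla z_j-e_j)$ with a cutoff times $e_j$ shows that $\iint_{P_{1/2}}\rho$ is bounded. By \eqref{EnergyIneq}, $\partial_tU_j\to0$ in $L^1(P_{1/2})$. Also $U_j(1-U_j)\le C\e\rho$. So a subsequence converges in $L^1(P_{1/2})$ to $1_{\{x\cdot e>s_0\}}$, for some $s_0\in[-\infty,\infty]$. The same test now shows that $\iint\rho\to0$ locally away from the plane $x\cdot e=s_0$.

Fix $\bar r$ small compared with $c_0$. Let $|x_0|\le\frac14$ and $0<r<\min(x_0\cdot e-s_0,\bar r)$. By Lemma \ref{Modica}, we may apply Lemma \ref{Clearing} with $\varphi(x)=(1-\eta')(r-F^\circ(x_0-x))$, for any $\eta'\in(0,1)$. Thus
\begin{align*}
\liminf_j z_j(x_0,t)\ge\min(x_0\cdot e-s_0,\bar r)\qquad\text{if }x_0\cdot e>s_0,
\end{align*}
uniformly for $t\in[-\frac18,0]$. By symmetry, the corresponding upper bound holds when $x_0\cdot e<s_0$. Since $z_j(0,0)\to0$, we get $s_0=0$.

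Finally, $\ell_+\cdot\nabla z_j\le F(\nabla z_j)\le1+o(1)$ wherever $|z_j|\le c_0/2$, and $\ell_+\cdot e=1$. Integrating in the direction $\ell_+$ across the plane gives the opposite bounds. So $z_j\to x\cdot e$ uniformly in a fixed cylinder $P_{r_1}$. The gradient bound there follows from Lemma \ref{Modica}.
\end{proof}

\section{Energy Estimates}\label{sec_Energy}

\subsection{Two slicing lemmas}

For a segment $I$ of a line $\{y,t\text{ fixed}\}$, put $\mathfrak e(I)=\int_I\rho Q_+d\sigma$ and $\mathfrak e_*(I)=\int_I\rho Q_*d\sigma$. A complete reversed layer has $\mathfrak e=1+\beta$ and $\mathfrak e_*=0$. Below this value the two quantities are comparable.

\begin{lemma}\label{Line}
Let $I$ be a closed segment such that $F(\nabla z)\le2$ in $P_{2\e}(X)$ for all $X\in I$. If $\mathfrak e(I)\le(1-\tau)(1+\beta)$, then
\begin{align*}
\mathfrak e(I)\le C_\tau\Big(\mathfrak e_*(I)+\e\max_{\partial I}\rho(z)\Big).
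\end{align*}
If moreover $I=[-2,2]$ and $|z-\sigma|<\frac12$ on $I$, then $\mathfrak e([-1,1])\le C_\tau\mathfrak e_*(I)$.
\end{lemma}
\begin{proof}
Let $\delta$ be a small multiple of $\tau$. Where $|\nabla z-e_-|\ge\delta/2$ we have $Q_+\le C_\tau Q_*$. It remains to treat those components $I'$ of $I\cap\{|\nabla z-e_-|<\delta\}$ that contain a point with $|\nabla z-e_-|<\delta/2$.

On such a component $z_\sigma=-(1+O(\delta))/\beta$ and $Q_+=(1+O(\delta))(1+1/\beta)$. If $z$ decreases from $s_1$ to $s_2$ along $I'$, then
\begin{align*}
\mathfrak e(I')=(1+O(\delta))(1+\beta)\big(\Phi(s_1)-\Phi(s_2)\big).
\end{align*}
Put $\lambda=\e\rho(s_1)+\e\rho(s_2)$. If $s_1s_2\geq0$, then $\mathfrak e(I')\le C\lambda$ by \eqref{Profile}. Otherwise $\Phi(s_1)-\Phi(s_2)\ge1-C\lambda$, and the hypothesis forces $\lambda\ge c\tau$. In both cases $\mathfrak e(I')\le C_\tau\lambda$.

At an endpoint of $I'$ interior to $I$ we have $|\nabla z-e_-|=\delta$. By Lemma \ref{Micro}, $\delta/2\le|\nabla z-e_-|\le\delta$ on an adjacent part of $I'$ of length $c_\tau\e$. So $\e\rho(z)\le C_\tau\mathfrak e_*(I')$ at that endpoint. Summing over $I'$ gives the first statement. In the second situation each $I'$ has length less than $1$, because $z$ decreases on it. So the components meeting $[-1,1]$ do not reach $\partial I$.
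\end{proof}

The next lemma is a quantitative form of Allard's strong constancy lemma \cite{All,DDG}.

\begin{lemma}\label{Constancy}
Let $D'\Subset D$ be balls in $\R^n$. Let $f\ge0$, $T$, $b$ be bounded on $D$, with $\nabla f=\dv T+b$. Put $m=\|f\|_{L^1(D)}$ and $\omega=\|T\|_{L^1(D)}+\|b\|_{L^1(D)}$. Then there is a constant $\bar f\in[0,Cm]$ with
\begin{align*}
\|f-\bar f\|_{L^1(D')}\le C(\omega+\sqrt{m\omega}),\qquad C=C(D,D').
\end{align*}
\end{lemma}
\begin{proof}
Take a ball $D''$ with $D'\Subset D''\Subset D$, and a radial mollifier $\zeta$ of small fixed radius. On $D''$ the function $f_0=f*\zeta$ satisfies $0\le f_0\le Cm$ and $|\nabla f_0|\le C\omega$. Let $K$ be the gradient of the Newtonian potential of the Dirac mass minus $\zeta$. It is supported in the same small ball as $\zeta$. Hence on $D''$
\begin{align*}
f_1:=f-f_0=\partial_jK_i*T_{ij}+K_i*b_i .
\end{align*}
The Calder\'on--Zygmund inequality gives $|\{|f_1|>\lambda\}\cap D''|\le C\min(1,\omega/\lambda)\le C\sqrt{\omega/\lambda}$. Since $f_1\ge-Cm$, we obtain $\int_{D''}(f_1)_-\le C\sqrt{m\omega}$. For a cutoff $\varphi$ between $D'$ and $D''$ we have $|\int\varphi f_1|\le C\omega$. Now use $|f_1|=f_1+2(f_1)_-$, and take for $\bar f$ any value of $f_0$ on $D'$.
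\end{proof}

We apply this to $f(y,t)=\int\psi(\sigma)^2\rho Q_+\,d\sigma$, where $\psi$ is a cutoff. Integrating the second identity in \eqref{Noether} over $\sigma$ gives, for almost every $t$,
\begin{align}\label{Horizontal}
\nabla_yf=\dv_yT+b,\qquad|T|+|b|\le C_\psi\int_{\spt\psi}\rho\,Q_*^{1/2}\big(Q_+^{1/2}+|z_t|\big)\,d\sigma .
\end{align}

\subsection{Caccioppoli inequality}

\begin{theorem}\label{Cacc}
There is $R_1\ge2$ with the following property. For each $\kappa>0$ there are $\eta,C_\kappa>0$ such that, if $z$ is $\eta$-flat in $P_r$ and $w=z-x\cdot e$, then for every constant $\lambda$
\begin{align*}
\iint_{P_{r/R_1}}\rho|\nabla w|^2\le\kappa\iint_{P_r}\rho|\nabla w|^2+\frac{C_\kappa}{r^2}\iint_{P_r}\rho\,(w-\lambda)^2 .
\end{align*}
\end{theorem}
\begin{proof}
After choosing $R_1$ and rescaling, it suffices to prove this with $\mathcal C_1$ on the left and $\mathcal C_6$ on the right. Put
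\begin{align*}
E=\iint_{\mathcal C_6}\rho Q_+\le C\eta,\qquad E_*=\iint_{\mathcal C_4}\rho Q_*\le E,\qquad\mathbb H=\iint_{\mathcal C_6}\rho\,(w-\lambda)^2 .
\end{align*}
By \eqref{EnergyIneq}, $\sup_t\int\rho Q_++\iint\rho z_t^2\le CE$ on $\mathcal C_5$. Test \eqref{Vertical} with a cutoff times $w-\lambda$. Lemma \ref{Algebra} and the bound $|J|\le C|\nabla w|$ give
\begin{align}\label{Unoriented}
E_*\le C\eta E+C\sqrt{E\,\mathbb H}.
\end{align}

Take $\psi$ supported in $(-3,3)$ and equal to $1$ on $[-2,2]$. For almost every $t\in(-1,0)$, apply Lemma \ref{Constancy} to \eqref{Horizontal}, with $D'=\{|y|<1\}$ and $D=\{|y|<3\}$. We have $m(t)\le CE$ and $\int\omega(t)\,dt\le C\sqrt{EE_*}$. For small $\eta$ we have $\bar f(t)\le\frac14$, so
\begin{align*}
\iint_{\{f>1/2\}}f\,dy\,dt\le2\iint|f-\bar f|\,dy\,dt\le CE^{3/4}E_*^{1/4},
\end{align*}
where the integrals are taken within $D'\times(-1,0)$. On the lines with $f\le\frac12$ we use the second part of Lemma \ref{Line}. Altogether $\iint_{\mathcal C_1}\rho Q_+\le CE^{3/4}E_*^{1/4}$. Now use \eqref{Unoriented} and Young's inequality.
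\end{proof}

\subsection{Excess convergence}

\begin{proposition}\label{ExcessConv}
For $\tau\in(0,1)$ there is $r_*>0$ with the following property. Let $u_j$ be solutions in $P_1$ that satisfy \eqref{Mass}, with $\e_j\to0$ and $\int_{P_1}x_{n+1}^2d\mu_j\to0$. Then, along a subsequence, $E(P_{r_*};e)\to0$ for one of the two vectors $e=\pm e_{n+1}/F(\pm e_{n+1})$.
\end{proposition}
\begin{proof}
Choose $r<1$ close to $1$ and $r_*$ small, such that $1-\tau<(1-\frac\tau2)r^n(r-r_*^2)$. Let $K=B_{(1+r)/2}\times(-r,0]$, and start with either choice of $e$. By \eqref{EnergyIneq} with $\ell=0$, the energies of the time slices and $\iint\rho z_t^2$ are locally bounded.

Test \eqref{Vertical} with $\sigma\varphi$, where $\varphi$ is a cutoff equal to $1$ on $K$. The terms containing the factor $\sigma$ tend to zero by Cauchy--Schwarz. So $\iint\varphi\rho J\cdot e\to0$, and Lemmas \ref{Algebra} and \ref{Modica} give
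\begin{align}\label{StarZero}
\iint_K\rho Q_*\to0 .
\end{align}
Now $\beta Q_++Q_-=(1+\beta)(H+\frac12)-(\beta\ell_++\ell_-)\cdot p$, and $\beta\ell_++\ell_-\in e^\perp$. By \eqref{StarZero}, one of the integrals $\iint_K\rho Q_\pm$ is at most $\mu_j(P_1)+o(1)$. Passing to a subsequence and replacing $e$ by $e_-$ if necessary, we obtain from \eqref{Mass}
\begin{align}\label{BelowTwo}
\iint_K\rho Q_+\,dy\,d\sigma\,dt\le(1-\tau)(1+\beta)\omega_n+o(1).
\end{align}

Let $\psi=1$ on $I=[-s_0,s_0]$, with support in $2I$, where $s_0$ is small depending on $r$. Let $\varphi(y)$ be supported in $\{|y|<r\}$, with $\int\varphi^2=1$, and put $m_j(t)=\int\varphi^2f_j\,dy$. By \eqref{Horizontal}, \eqref{StarZero} and Lemma \ref{Constancy},
\begin{align}\label{NearlyConst}
f_j-m_j\to0\quad\text{in }L^1(\{|y|<r\}\times(-r,0)).
\end{align}
The function $p\mapsto DQ_+(p)\cdot\nabla\varphi$ vanishes at $e$ and at $e_-$, because $v\cdot\nabla\varphi=0$. So its square is at most $CQ_*$. The energy outside $\{|\sigma|<s_0\}$ tends to zero. Hence \eqref{EnergyIneq}, with the test function $\varphi\psi$, gives
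\begin{align}\label{NearlyMono}
m_j(t_2)\le m_j(t_1)+o(1)\qquad\text{uniformly for }-r<t_1<t_2\le0 .
\end{align}

By \eqref{BelowTwo}, $f_j\le(1-\frac\tau4)(1+\beta)$ on a subset of $\{|y|<r\}\times(-r,-r_*^2)$ whose measure is bounded below. Choose $(y_j,t_j)$ in this set so that the three quantities
\begin{align*}
f_j-m_j,\qquad\mathfrak e_*(2I),\qquad\int_{2I}\sigma^2\rho\,(H+\tfrac12)\,d\sigma
\end{align*}
tend to zero there. For small $s_0$, Lemma \ref{Modica} leaves two possibilities on this line. Either $|z_j|$ is bounded below on $I$, and $\mathfrak e(I)$ is exponentially small, or Lemma \ref{Line} applies. In the second case the endpoint term is at most a constant times the third quantity above. In both cases $f_j(y_j,t_j)\to0$, so $m_j(t_j)\to0$. By \eqref{NearlyMono} and \eqref{NearlyConst}, $f_j\to0$ in $L^1(\{|y|<r\}\times(-r_*^2,0))$. This proves the proposition.
\end{proof}

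\begin{remark}\label{RegularPoints}
Let $\mu_j\to\mu$ with $\e_j\to0$. By \eqref{Profile} and Lemma \ref{Modica}, each point of $\spt\mu$ is a limit of points $X_j$ with $z_j(X_j)\to0$. Now let $X$ be a regular point. Then there are arbitrarily small scales at which, for large $j$ and after a rotation, \eqref{Mass} holds with a fixed $\tau$, while the height and $|z_j|$ at the centre are as small as we please. The centres can be taken slightly later than $X$. So the conclusions of Proposition \ref{ExcessConv} and Lemma \ref{Flat}, and later those of Theorem \ref{Main}, apply in a full neighbourhood of $X$.
\end{remark}

\section{Approximation by heat equation and excess decay}\label{sec_Decay}

\begin{proof}[Proof of Theorem \ref{Decay}]
Take solutions for which $\e_j$, $z_j(0,0)$ and $\delta_j^2=E(P_1;e_j)>0$ tend to zero. It suffices to find, along a subsequence, vectors $e_j'$ with $F(e_j')=1$ and
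\begin{align}\label{Goal}
\limsup_j\delta_j^{-1}|e_j'-e_j|\le C,\qquad\limsup_j\delta_j^{-2}E(P_r;e_j')\le Cr^2\quad\text{for }0<r\le c .
\end{align}
The theorem then follows by contradiction, with $C\theta<1$.

We may assume that $e_j\to e$. We use the coordinates $(y,\sigma)$ attached to $e_j$, which converge to those attached to $e$, and we often omit $j$. Put $w=z-x\cdot e_j$. By Lemma \ref{Flat} and \eqref{EnergyIneq}, after a fixed rescaling we have
\begin{align*}
\e+|w|\le\eta,\quad F(\nabla z)\le1+\eta\quad\text{in }\mathcal C_2,\qquad\iint_{\mathcal C_1}\rho\,(|\nabla w|^2+w_t^2)\le C\delta^2,
\end{align*}
where $\eta=\eta_j\to0$. Let $S$ increase from $0$ to $1$ on $[-\e,\e]$, with $0\le S'\le C\rho$. On the base $\hat{\mathcal C}=\{|y|<1\}\times(-1,0)$ define
\begin{align*}
f=\int_{-1}^1\rho\,(|\nabla w|^2+w_t^2)\,d\sigma,\qquad M=\int_{-1}^1\rho\,d\sigma,\qquad\hat w=\int_{-1}^1\big(S(z)-S(\sigma)\big)\,d\sigma .
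\end{align*}
Integration by parts shows that $\hat w=\int_{-1}^1wS'(z)z_\sigma\,d\sigma$. Since $M=\int\rho z_\sigma-\int\rho w_\sigma$, we have
\begin{align}\label{BaseBounds}
|M-1|\le o(1)+C(\sqrt f+f),\qquad|\hat w|\le\eta,\qquad|\nabla_{y,t}\hat w|\le C\sqrt{Mf}\le C(\sqrt f+f).
\end{align}

\begin{claim}\label{Poincare}
On every line, $\int_{-1}^1\rho\,(w-\hat w)^2d\sigma\le C\eta^2f$.
\end{claim}
\begin{proof}[Proof of Claim]
Fix a small $c_1>0$. If $f\ge c_1$, the left side is at most $4\eta^2M\le C\eta^2f$. Suppose that $f<c_1$, and let $\sigma_0$ be a zero of $z$. Where $z_\sigma<0$ we have $w_\sigma^2\ge|z_\sigma|$. So $z$ cannot decrease through $[-\e,0]$ or through $[0,\e]$, if $c_1$ is small enough. Thus $z>-\e$ for $\sigma>\sigma_0$, and $z<\e$ for $\sigma<\sigma_0$. It follows that $V=\Phi(z)-1_{\{\sigma>\sigma_0\}}$ satisfies $|V|\le C\e\rho$.

Put $\tilde w=w-w(\sigma_0)$. Since $V(1)<0<V(-1)$,
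\begin{align*}
0\ge\int_{-1}^1\partial_\sigma(V\tilde w^2)=\int_{-1}^1\rho\,(1+w_\sigma)\tilde w^2+2V\tilde ww_\sigma .
\end{align*}
Hence $\int\rho\tilde w^2\le C\eta\int\rho|\tilde w||w_\sigma|$, and so $\int\rho\tilde w^2\le C\eta^2f$. Finally, $|\hat w-w(\sigma_0)|\le C\int\rho|\tilde w|\le C\eta\sqrt f$.
\end{proof}

Let $\lambda_j$ be the mean of $\hat w$, and put $\bar h_j=(\hat w-\lambda_j)/\delta$.

\begin{claim}\label{Strong}
Along a subsequence, $\bar h_j\to\bar h$ in $L^2(\hat{\mathcal C})$, with $\|\bar h\|_{L^2}\le C$. For every continuous $\varphi$,
\begin{align*}
\int_{-1}^1\rho\Big(\frac{w-\lambda_j}\delta-\varphi\Big)^2d\sigma\to\big(\bar h-\varphi|_{\sigma=0}\big)^2\qquad\text{in }L^1(\hat{\mathcal C}).
\end{align*}
\end{claim}
\begin{proof}[Proof of Claim]
By \eqref{BaseBounds}, $\bar h_j$ is bounded in $W^{1,1}$, so a subsequence converges almost everywhere. Let $\mathcal I$ be the Riesz potential of order one on $\hat{\mathcal C}\subset\R^{n+1}$. Then
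\begin{align*}
|\bar h_j|\le C\delta^{-1}\mathcal I(\sqrt f)+\delta^{-1}\min(2\eta,C\,\mathcal If).
\end{align*}
The first term is bounded in $L^q$ for some $q>2$. The square of the second has integral at most $C\eta\delta^{-2}\|f\|_{L^1}\to0$. So the convergence holds in $L^2$. Next, $\iint f\bar h_j^2\le C\eta^2$, so \eqref{BaseBounds} gives $\iint|M-1|(1+\bar h_j^2)\to0$. Also $\rho(z)$ is exponentially small where $|\sigma|$ is bounded below. The rest follows from Claim \ref{Poincare}.
\end{proof}

We now identify $\bar h$. The measures $\delta^{-1}\rho\nabla w$ and $\delta^{-1}\rho w_t$ subconverge to measures on $\{\sigma=0\}$, with densities $\mathfrak p$ and $\mathfrak q$ in $L^2(\hat{\mathcal C})$. If $\partial$ is $\partial_t$ or $\partial_{y_i}$, then
\begin{align*}
\rho\,\partial w=\partial\big((w-\lambda_j)\rho\,(1+w_\sigma)\big)-\partial_\sigma\big((w-\lambda_j)\rho\,\partial w\big).
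\end{align*}
The quadratic terms under the derivatives are $O(\delta^2)$ in $L^1$. Hence $\mathfrak q=\bar h_t$, and $\mathfrak p-\nabla\bar h$ is a multiple of $e$. Here $\bar h$ is regarded as a function of $(x,t)$ that does not depend on $\sigma$.

Let $A=D^2H(e)$, so that $Ae=DF(e)$. By Lemma \ref{Algebra}, $J=A\nabla w+O(|\nabla w|^2)$. Divide \eqref{Vertical} by $\delta$ and pass to the limit. Test functions of the form $\sigma\varphi(y,t)$ give $Ae\cdot\mathfrak p=0$. Thus $\mathfrak p=\Pi\nabla\bar h$, where $\Pi$ is the projection along $e$ onto $(Ae)^\perp$. Test functions of the form $\varphi(y,t)$ give
\begin{align*}
\iint_{\hat{\mathcal C}}\bar h_t\varphi+A\,\Pi\nabla\bar h\cdot\Pi\nabla\varphi=0 .
\end{align*}
This is the heat equation, up to a linear change of the variable $y$. So $\bar h$ is smooth up to $t=0$. With $\mathfrak p_0=\Pi\nabla\bar h(0,0)$ we have $|\mathfrak p_0|\le C$, and
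\begin{align*}
|\bar h(y,t)-\bar h(0,0)-\mathfrak p_0\cdot y|\le C(|y|^2+|t|)\qquad\text{for }|y|^2+|t|\le\tfrac14 .
\end{align*}

Put $e_j'=(e_j+\delta\mathfrak p_0)/F(e_j+\delta\mathfrak p_0)=e_j+\delta\mathfrak p_0+o(\delta)$, and
\begin{align*}
\mathcal D(r)=\limsup_j\delta^{-2}\iint_{P_r}\rho|\nabla z-e_j'|^2 .
\end{align*}
For $r\le c$ we have $\mathcal D(r)\le C$. By Claim \ref{Strong},
\begin{align*}
\limsup_j\delta^{-2}\iint_{P_r}\rho\,\big(z-x\cdot e_j'-\lambda_j-\delta\bar h(0,0)\big)^2\le Cr^{n+6}.
\end{align*}
For fixed $r$ and large $j$, Theorem \ref{Cacc} applies in the direction $e_j'$ with $\kappa=R_1^{-n-5}$. It gives $\mathcal D(r/R_1)\le R_1^{-n-5}\mathcal D(r)+Cr^{n+4}$. By iteration $\mathcal D(r)\le Cr^{n+4}$, which proves \eqref{Goal}.
\end{proof}

\section{The gap theorem}\label{sec_Gap}

We first reduce the Gaussian hypothesis to \eqref{Mass} and \eqref{Height}. This step is not needed for Theorems \ref{Main} and \ref{Cut}. It uses the following known result.

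\begin{theorem}[\cite{Ilm,Son,Ton}]\label{IST}
Let $F,W$ be as in Theorem \ref{Gauss}. Let $u_j$ be solutions in an open cylinder, with $\e_j\to0$. Suppose that the energies of the time slices and $\iint\e_j(\partial_tu_j)^2$ are locally uniformly bounded. Then a subsequence of $\mu_j$ converges to $\mu_t\,dt$, where $(\mu_t)$ is an integral Brakke flow.
\end{theorem}

\begin{proposition}\label{GaussToFlat}
Let $F,W,\Lambda$ be as in Theorem \ref{Gauss}, and let $\delta>0$. There is $R_0$ with the following property. Suppose that \eqref{GaussHyp} holds and that $\e,|z(0,0)|\le1/R_0$. Then for some $r\in[1/R_0,1]$, after rescaling $P_r$ to $P_1$ and rotating, we have $\mu(P_1)\le\frac32\omega_n$, and $\e$, $|z(0,0)|$, $\int_{P_1}x_{n+1}^2d\mu$ are at most $\delta$.
\end{proposition}
\begin{proof}
Take counterexamples with $R_0=j\to\infty$. By \eqref{GaussHyp}, \eqref{EnergyIneq} and Theorem \ref{IST}, they subconverge to an integral Brakke flow in $\R^{n+1}\times(-1,0)$. By the local monotonicity formula \cite{Eck}, the Gaussian integral of this flow with the cutoff $(1-(|x|^2+2nt)/R^2)_+^3$ is non-increasing. Averaging in $t$ and letting $R\to\infty$ shows that its Gaussian density $\Theta$ at $(0,0)$ is at most $\Lambda$. A tangent flow at $(0,0)$ is self-similar and integral for $t<0$, with Gaussian area $\Theta$; see \cite{Whi97}. By a diagonal argument it is a limit of rescalings of our solutions, by factors $r_j\ge1/j$, along which $\e\to0$ and $z(0,0)\to0$. We work with these rescalings.

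No energy concentrates at $t=0$. Indeed, for $q=(R^2-|x|^2-2(n+1)t)_+$, the identities \eqref{Noether} with $\ell=0$ give
\begin{align*}
\frac d{dt}\int q^3\rho\,(H+\tfrac12)\le3\int q|\nabla q|^2\rho\,(|\nabla z|^2-1),
\end{align*}
and the right side is at most $o(1)$ by Lemma \ref{Modica}. The tangent flow is not zero. Otherwise $E(P_1;e)\to0$ for every $e$, and Lemma \ref{Flat} would make $z$ flat in all directions at once.

Since $\Theta<2$, the time slices of the tangent flow have multiplicity one, and almost every point of each slice is regular. By Remark \ref{RegularPoints}, both limit phases have positive upper density at such a point. Conversely, the perimeter of the phases is dominated by the energy, since $|\nabla\Phi(z)|\le\rho(H+\frac12)$. So almost every slice is a reduced boundary. As $\Theta<\Lambda_n$, the tangent flow is a hyperplane of multiplicity one. The conclusion therefore holds for large $j$, a contradiction.
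\end{proof}

\begin{proof}[Proof of Theorem \ref{Gap}]
Under the rescalings, $\e$ and $z(0,0)$ tend to zero. We use Proposition \ref{ExcessConv}, preceded in case (ii) by Proposition \ref{GaussToFlat}. This gives radii $R_j'\to\infty$ and vectors $e_j$ with $E(P_{R_j'};e_j)\le\delta_1$. For each large fixed $r$, Corollary \ref{Iterate} gives $\min_eE(P_r;e)\le Cr/R_j'\to0$. Hence $\nabla z$ is a constant $e$ with $F(e)=1$, and $z_t=0$ by \eqref{zEq}.
\end{proof}

\section{Regularity of all level sets}\label{sec_Reg}

\subsection{Lipschitz regularity}

The excess says little about the region where $\rho$ is exponentially small. There we use the maximum principle.

\begin{lemma}\label{TailGradient}
Fix $e$ with $F(e)=1$, and $\eta>0$. Let $u_j$ be solutions in $P_1$ with $\e_j\to0$, $F(\nabla z_j)\le2$ and $|z_j-x\cdot e-\lambda_j|\le\eta$ for some constants $\lambda_j$. Suppose that for each $L'$ we have $Q_+(\nabla z_j)\le\eta+o(1)$ on $\{|z_j|\le L'\e_j\}$. Then
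\begin{align*}
\limsup_j\sup_{P_{1/2}}Q_+(\nabla z_j)\le C\eta .
\end{align*}
\end{lemma}
\begin{proof}
Choose $L_j\to\infty$ such that $Q_+\le\eta+o(1)$ on $\{|z|\le2L_j\e\}$. By symmetry it suffices to treat $\{z\ge L_j\e\}$. We have $\cL_0z=a(1+F^2)$, and $Q_+$ is convex. So by \eqref{zLin} and \eqref{Profile}, for suitable $C,c$ the function $Y=Q_+(\nabla z)+Ce^{-cz/\e}$ is a weak subsolution of $\cL_0$ in $\{z>L\e\}$. Put
\begin{align*}
w=z-x\cdot e-\lambda_j+2\eta\in[\eta,3\eta],\qquad\psi=\frac K{(1-|x|^2)(1+t)} .
\end{align*}
Here $K\ge2$ is a large constant, and $|\nabla\psi|\le2\psi^2/K$. It is enough to show that $Y\le\psi w$ on $\{z\ge L_j\e\}$ for large $j$.

If not, then along a subsequence $Y-\psi w$ has a positive maximum on this set, at a point $X_j$. We have $z(X_j)\ge2L_j\e$ and $\psi(X_j)\le C/\eta$. Let $\psi_*$, $\nabla\psi_*$, $w_*$ and $p$ be subsequential limits of $\psi$, $\nabla\psi$, $w$ and $\nabla z$ at $X_j$. Then $Q_+(p)\ge\psi_*w_*$.

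Rescale by $\e$ about $X_j$. By Lemma \ref{Micro}, $(z-z(X_j))/\e$ and its gradient subconverge locally uniformly. The limit $z_\infty$ is an ancient solution of \eqref{zEq} with $a$ replaced by a constant $a_\infty>0$. By maximality $Q_+(\nabla z_\infty)\le Q_+(p)$, and so
\begin{align*}
DQ_+(p)\cdot(\nabla z_\infty-p)\le-c|\nabla z_\infty-p|^2 .
\end{align*}
The left side solves the linearised equation and vanishes at the origin. By the strong maximum principle $\nabla z_\infty\equiv p$. Hence $z_\infty=p\cdot x+a_\infty(1-F(p)^2)t$.

In the rescaled variables, $V_j=(Y-Y(X_j))/\e$ is a subsolution of a uniformly parabolic equation in divergence form, whose drift converges locally uniformly to $b=2a_\infty DH(p)$. We have $V_j(0,0)=0$. By maximality,
\begin{align*}
V_j\le l+o(1)\quad\text{locally uniformly},\qquad l=\psi_*(z_\infty-x\cdot e)+w_*\nabla\psi_*\cdot x .
\end{align*}
The function $l$ is linear. By uniform convexity, $1+F(p)^2-2DH(p)\cdot e\ge cQ_+(p)$. So for large $K$
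\begin{align*}
c_*:=(\partial_t+b\cdot\nabla)l\ge a_\infty\big(c\,\psi_*Q_+(p)-Cw_*\psi_*^2/K\big)>0 .
\end{align*}
In the coordinates $(x-bt,t)$ the drift tends to zero. In these coordinates $V_j\le C_*R+c_*t$ on $P_R$ for large $j$, with $C_*$ independent of $R\ge1$. Thus $C_*R-V_j$ is a non-negative supersolution in $P_R$. It is at least $c_*R^2/2$ for $t\le-R^2/2$, and it equals $C_*R$ at the origin. For large $R$ this contradicts the weak Harnack inequality.
\end{proof}

\begin{corollary}\label{Lipschitz}
For $\tau\in(0,1)$ there is $r_2>0$ with the following property. Let $\delta>0$, and let $u$ satisfy \eqref{Mass}. If $\e$, $|z(0,0)|$ and $\int_{P_1}x_{n+1}^2d\mu$ are small enough depending on $\tau$ and $\delta$, then
\begin{align*}
|z-x\cdot e|+|\nabla z-e|\le\delta\quad\text{in }P_{r_2}
\end{align*}
for one of the two vectors $e=\pm e_{n+1}/F(\pm e_{n+1})$.
\end{corollary}
\begin{proof}
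Take a sequence along which the three quantities tend to zero. By Proposition \ref{ExcessConv} and Lemma \ref{Flat}, a subsequence is $o(1)$-flat in $P_{4r_2}$, where $4r_2=r_1r_*$. Let $X_j\in P_{2r_2}$ satisfy $|z_j(X_j)|\le L'\e_j$. Corollary \ref{Iterate}, with $r=(1+L')\e_j/\delta_1$, shows that the mean of $|\nabla z_j-e|^2$ over $P_{\e_j}(X_j)$ tends to zero. By Lemma \ref{Micro}, $\nabla z_j(X_j)\to e$. So Lemma \ref{TailGradient} applies in $P_{2r_2}$ for every $\eta>0$.
\end{proof}

\subsection{The equation of the level sets}

Where $\partial_{n+1}z>0$, define $h$ by $z(y,h(y,s,t),t)=s$. From now on $y=(x_1,\dots,x_n)$ and $\mathcal C_r=\{|y|<r,\ |s|<r,\ -r^2<t\le0\}$. We write $D=(\nabla_y,\partial_s)$. The symbol $\partial$ denotes a derivative in $y$ or in $t$, and $\partial^\gamma$ is a product of $|\gamma|$ such derivatives. The \emph{core} is the set $\{|s|\le L\e\}$.

We have $\nabla z=(-\nabla_yh,1)/h_s$ and $z_t=-h_t/h_s$. Put $\cE(p',q)=H(-p',1)/q+q/2$ for $q>0$. Its Hessian is positive definite, and $2\cE_q(Dh)=1-F(\nabla z)^2$. By the chain rule, \eqref{zEq} becomes
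\begin{align}\label{HodDiv}
\frac{h_t}{h_s}=\frac1{\rho(s)}\dv\big(\rho(s)D\cE(Dh)\big),
\end{align}
where the divergence is taken in $(y,s)$. Equivalently,
\begin{align}\label{Hod}
h_t=A(Dh):D^2h-a(s)N(Dh),\qquad A=qD^2\cE,\quad N=2q\cE_q .
\end{align}
Note that $N_q(Dh)=1+F(\nabla z)^2$, and that $\partial$ commutes with multiplication by $a$ and $\rho$.

Let $p^\circ$ range over a compact subset of $\{q>0,\ N=0\}$. If $|Dh-p^\circ|\le\delta$ in $P_{2\e}(X)$, with $\delta$ small, then interior estimates for the rescaled equation show that
\begin{align}\label{MicroH}
\text{each derivative of $h$ of parabolic order $m\ge2$ is $O_m(\delta\e^{1-m})$ in $P_\e(X)$.}
\end{align}
Let $\|\varphi\|_X$ be the parabolic $C^{1/2}$ norm of $\varphi$ on $P_\e(X)$, with distances measured in units of $\e$. Put $[Z]_X=\|DZ\|_X+\e\|D^2Z\|_X$.

\subsection{Estimates outside the core}

We fix the following data, on which constants may now depend.
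\begin{enumerate}[(i)]
\item A relatively open set $\Omega\subset\{t\le0\}$, and $h^\circ\in C^\infty(\Omega)$ with $h^\circ_s>0$ and $N(Dh^\circ)=0$.
\item A Lipschitz function $\chi\ge0$ on $\Omega$, smooth up to $\{s=0\}$ from either side, with
\begin{align*}
\sgn(s)\,DN(Dh^\circ)\cdot D\chi\ge1\qquad\text{for }s\ne0 .
\end{align*}
\item A number $\lambda>0$ such that $\Omega_\lambda=\{\chi\le\lambda\}$ is compact.
\end{enumerate}
Let $h$ solve \eqref{Hod} in $\Omega$, and put $f=h-h^\circ$. We assume that
\begin{align}\label{SmallData}
\e\le\delta,\qquad|Df|\le\delta\ \text{ in }\Omega_\lambda,\qquad|\partial^\gamma f|\le\delta\ \text{ in the core of }\Omega_\lambda\text{ for }|\gamma|=1,2 .
\end{align}
The linearisation of \eqref{Hod} at $h$ is
\begin{align*}
\cL Z=Z_t-A(Dh):D^2Z+b\cdot DZ,\qquad b=a\,DN(Dh)-DA(Dh):D^2h .
\end{align*}
The first lemma says that, for this operator, derivatives in $s$ are controlled by derivatives in $(y,t)$.

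\begin{lemma}\label{Normal}
There are $R,C$ such that the following holds for small $\delta$. If $P_{3R\e}(X)\subset\Omega_\lambda$ and $Z$ is smooth, then
\begin{align*}
[Z]_X\le\frac14\sup_{P_{R\e}(X)}|DZ|+C\sup_{X'\in P_{R\e}(X)}\big(|\partial Z(X')|+\e\|\cL Z\|_{X'}\big).
\end{align*}
\end{lemma}
\begin{proof}
Take counterexamples with $R=C=j$, $\delta\to0$ and $[Z]_X=1$. Rescale $(Z-Z(X))/\e$ by $\e$ about $X$. On expanding cylinders its gradient is at most $4$, while its derivatives in $(y,t)$ and the right side of its equation tend to zero. By \eqref{MicroH} and Schauder estimates, it subconverges to a function $Z_\infty(s)$ with bounded derivative. This function satisfies $Z_\infty(0)=0$ and $Z_\infty''=c_1a_\infty(s)Z_\infty'$, for some $c_1>0$. Here $a_\infty$ is either a non-zero constant or a translate of $\e a(\e\,\cdot)$. In both cases $\exp(c_1\int_0^sa_\infty)$ is unbounded, so $Z_\infty=0$. The Schauder estimate then gives $[Z]_X\to0$, a contradiction.
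\end{proof}

\begin{lemma}\label{Tail}
There is $\delta_2>0$, depending only on the data, with the following property. Assume \eqref{SmallData} with $\delta=\delta_2$. Let $k\ge2$, $M\ge1$ and $\lambda''<\lambda'\le\lambda$. Suppose that $|\partial^\gamma f|\le M$ in the core of $\Omega_{\lambda'}$ for $1\le|\gamma|\le k$. Then
\begin{align*}
|\partial\partial^\gamma f|+|D\partial^\gamma f|\le C(k,M,\lambda',\lambda'')\quad\text{in }\Omega_{\lambda''},\qquad|\gamma|\le k-1 .
\end{align*}
\end{lemma}
\begin{proof}
We may take $\e$ as small as we like in terms of $k,M,\lambda',\lambda''$, since otherwise interior estimates suffice. Put $m_i(X)=\max_{|\gamma|=i}[\partial^\gamma f]_X$. Decrease $\lambda'$ slightly. By \eqref{MicroH}, we then have $m_0\le C\delta$ on $\Omega_{\lambda'}$, and each derivative of $f$ is bounded there by a power of $1/\e$.

Apply $\partial^\gamma$ to \eqref{Hod}. Since $N(Dh^\circ)=0$, the function $h^\circ$ solves \eqref{Hod} up to a smooth error that does not depend on $\e$. So $\e\|\cL\partial^\gamma f\|_X$ is bounded by $C\e$ plus a sum of non-empty products of factors $m_i$. In each product, every index is less than $|\gamma|$ and the indices add up to at most $|\gamma|$. Thus
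\begin{align}\label{Sources}
\e\|\cL\partial^\gamma f\|_X\le\begin{cases}
C\delta,&|\gamma|=1,\\
C(\delta+m_1+m_1^2),&|\gamma|=2,\\
C'(1+m_{i-1}),&|\gamma|=i\ge3,
\end{cases}
\end{align}
where $C'$ depends on $i$ and on bounds for $m_0,\dots,m_{i-2}$.

Outside the core, $b\cdot D\chi\ge c/\e$ when $\delta$ is small. So there is $\kappa>0$ such that
\begin{align}\label{Barrier}
\e\cL e^{K\chi}\ge cKe^{K\chi}\qquad\text{for }|s|\ge L\e,\quad0<K\le\kappa/\e .
\end{align}
We take $\kappa$ so small that $e^{\kappa\chi/\e}$ varies by a factor of at most $2$ on each cylinder $P_{R\e}(X)$, with $R$ from Lemma \ref{Normal}.

We treat the orders $i=1,\dots,k$ in turn, shrinking the domain a little each time. Suppose that the earlier steps hold on $\Omega_{\lambda_1}$, and let $\lambda_2<\lambda_1$. Define $\Psi=\Psi_1+\Psi_2$ by
\begin{align*}
\Psi_1=\begin{cases}2\delta e^{K\chi},&i\le2,\\2Me^{K\chi},&i\ge3,\end{cases}\qquad\qquad\Psi_2=\Theta e^{\kappa(\chi-\lambda_2)/\e}.
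\end{align*}
The constant $K$ is chosen below, and $\Theta\ge1$ is the least number for which $|\partial^\gamma f|\le\Psi$ on $\Omega_{\lambda_1}$ for all $|\gamma|=i$. Outside $\Omega_{(\lambda_1+\lambda_2)/2}$, the function $\Psi$ exceeds any given power of $1/\e$.

Let $i\ge2$, and let $\mathfrak m$ be the supremum of $m_{i-1}/\Psi$ on $\Omega_{\lambda_1}$. If $\mathfrak m\ge1$, it is attained in $\Omega_{(\lambda_1+\lambda_2)/2}$. There Lemma \ref{Normal}, with \eqref{Sources} at order $i-1$, gives $\mathfrak m\le\frac12\mathfrak m+C$. Hence
\begin{align}\label{NormalBound}
m_{i-1}\le C\Psi .
\end{align}
For $i=2$ this constant depends only on the data.

We claim that $\Theta=1$. Otherwise $\pm\partial^\gamma f$ touches $\Psi$ from below, for some $|\gamma|=i$. The touching point lies in $\Omega_{(\lambda_1+\lambda_2)/2}$ and outside the core. By \eqref{Barrier}, at that point
\begin{align}\label{Touch}
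c\big(K\Psi_1+\kappa\e^{-1}\Psi_2\big)\le\e|\cL\partial^\gamma f| .
\end{align}

For $i=1$ the right side is at most $C\delta$, which is impossible for large $K$. So $|\partial f|\le C\delta$ on a slightly smaller domain, and Schauder estimates give $m_1\le C\delta/\e$.

For $i=2$ we therefore have $m_1\le C\min(\Psi,\delta/\e)$. The right side of \eqref{Touch} is at most $C(\Psi_1+\Psi_1^2)+C\delta\e^{-1}\Psi_2$. Choose $K$ large, and then $\delta_2$ so small that $\Psi_1\le1$ and $C\delta_2<c\kappa$. This gives a contradiction, and it fixes $\delta_2$.

For $i\ge3$ the right side of \eqref{Touch} is at most $C'\Psi$, by \eqref{Sources} and \eqref{NormalBound}. This is impossible for large $K$ and small $\e$.

Thus $\Theta=1$, and $\Psi$ is bounded on $\Omega_{\lambda_2}$. Together with \eqref{NormalBound}, this completes step $i$.
\end{proof}

\subsection{Estimates in the core}

\begin{lemma}\label{Core}
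Let $k\ge k_0:=n+4$. Let $h$ solve \eqref{HodDiv} in $\mathcal C_r$, with $h_s\ge1/M$ and $|\partial\partial^\gamma h|+|D\partial^\gamma h|\le M$ for $|\gamma|\le k-1$. Then $|\partial^\gamma h|\le C(k,M,r)$ in the core of $\mathcal C_{r/2}$ for $1\le|\gamma|\le k+1$.
\end{lemma}
\begin{proof}
We may assume that $L\e\le r/2$. Put $Y_m=1+\sum_{|\gamma|\le m}(|D\partial^\gamma h|+|\partial^\gamma h_t|)$. We show by induction that, for $m\le2k-2$, the function $Y_m$ is bounded in $L^2(\rho\,dy\,ds\,dt)$ on every smaller cylinder. This is clear for $m=0$. For $|\gamma|=m\ge1$, the function $Z=\partial^\gamma h$ solves
\begin{align*}
\frac{Z_t}{h_s}-\frac1\rho\dv\big(\rho\,(D^2\cE\,DZ+\mathcal R)\big)=\mathcal S .
\end{align*}
Up to smooth functions of $Dh$, the terms of $\mathcal R$ are products of at least two factors $D\partial^{\gamma_i}h$ with $\gamma_i\ne0$. The terms of $\mathcal S$ are products of one factor $\partial^{\gamma_0}h_t$ and at least one such factor. In both cases the $\gamma_i$ add up to $\gamma$. Since $m+1\le2k-1$, each term of $\mathcal R$, $\mathcal R_t$ and $\mathcal S$ has at most one factor with $|\gamma_i|\ge k$, and the other factors are bounded. Therefore
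\begin{align*}
|Z|+|\mathcal R|\le CY_{m-1},\qquad|\mathcal S|+|\mathcal R_t|\le CY_{m-1}+C\sum_{|\gamma'|=m}|D\partial^{\gamma'}h| .
\end{align*}
The coefficients $1/h_s$ and $D^2\cE(Dh)$ have bounded time derivatives. Let $\varphi$ be a cutoff vanishing near the parabolic boundary. Testing with $\rho\varphi^2Z$ and summing over $\gamma$ bounds $\iint\rho\varphi^2|DZ|^2$. Next test with $\rho\varphi^2Z_t$, for a smaller cutoff, and integrate the term $\rho\varphi^2\mathcal R\cdot DZ_t$ by parts in $t$. The resulting term at $t=0$ is absorbed by $\int\rho\varphi^2|DZ|^2$ at $t=0$, with an error at most $C\iint\rho\,|\partial_t(\varphi^2|\mathcal R|^2)|\le C$. This bounds $\iint\rho\varphi^2Z_t^2$ and closes the induction.

In the core $\rho\ge c/\e$, so $\sup_{|s|\le L\e}Z^2\le C\int_{-L\e}^{L\e}\rho\,(Z^2+\e^2Z_s^2)\,ds$. Hence, for each $|s|\le L\e$, the function $\partial h(\cdot,s,\cdot)$ is bounded in $H^{2k-3}$ of the $n+1$ variables $(y,t)$. Since $k-3>\frac{n+1}2$, this space embeds in $C^k$.
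\end{proof}

We now alternate Lemmas \ref{Tail} and \ref{Core} on a slowly decreasing family of sets $\Omega_{\lambda'}$, applying the latter on small cylinders centred on $\{s=0\}$. This gives the following.

\begin{proposition}\label{AllOrders}
Assume \eqref{SmallData} with $\delta=\delta_2$, and that $|\partial^\gamma f|\le M$ in the core of $\Omega_\lambda$ for $1\le|\gamma|\le k_0$. Then, for every $\lambda'<\lambda$ and every $\gamma$,
\begin{align*}
|\partial\partial^\gamma h|+|D\partial^\gamma h|\le C(\gamma,M,\lambda')\qquad\text{in }\Omega_{\lambda'} .
\end{align*}
\end{proposition}

It remains to remove the hypotheses on the core.

\begin{proposition}\label{LipToSmooth}
Let $p^\circ=(0,F(e_{n+1}))$. There are $\delta_3,r_3>0$ with the following property. If $h$ solves \eqref{Hod} in $\mathcal C_1$, with $\e\le\delta_3$ and $|Dh-p^\circ|\le\delta_3$, then $|\partial\partial^\gamma h|+|D\partial^\gamma h|\le C_\gamma$ in $\mathcal C_{r_3}$ for every $\gamma$.
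\end{proposition}
\begin{proof}
Take $h^\circ=F(e_{n+1})s$, $\chi=|s|+c(|y|^2-t)$ and $\lambda=c$, with $c$ small. Write $\langle\gamma\rangle$ for the parabolic order of $\partial^\gamma$. On the core define the inverse length
\begin{align*}
\mathcal K=\max\big\{|\partial^\gamma h|^{1/(\langle\gamma\rangle-1)}:\ |\gamma|\le k_0,\ \langle\gamma\rangle\ge2\big\}.
\end{align*}

\begin{claim}\label{Improve}
There is $r>0$ such that the following holds for small $\delta$. Suppose that $\e\le\delta$, $|Df|\le\delta$ in $\mathcal C_2$, and $\mathcal K\le1$ in the core of $\mathcal C_2$. Then the asserted bounds hold in $\mathcal C_r$, and $\mathcal K\le\frac14$ in the core of $\mathcal C_r$.
\end{claim}
\begin{proof}[Proof of Claim]
Since $\cE_q(p^\circ)=0$, equation \eqref{HodDiv} is unchanged if we subtract from $\cE$ its affine approximation at $p^\circ$. Testing with $\rho\varphi^2f_t$ then gives $\iint_{\mathcal C_{3/2}}\rho f_t^2\le C\delta^2$. So $f$ has oscillation at most $C\delta$ on $\mathcal C_{3/2}$. Interpolation in $(y,t)$ with the bound $\mathcal K\le1$ shows that \eqref{SmallData} holds with $\delta_2$, if $\delta$ is small. Proposition \ref{AllOrders} gives the bounds in a fixed cylinder $\mathcal C_r$. A second interpolation, between the oscillation and the derivatives of order $k_0+1$, gives $\mathcal K\le\frac14$.
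\end{proof}

By \eqref{MicroH}, $\e\mathcal K\le C\delta_3^{1/(2k_0)}$ in the core of $\overline{\mathcal C_{1/2}}$. On this set, maximise the product of $\mathcal K$ with $\frac12-\max(|y|,\sqrt{|t|})$. Suppose that the maximum is at least $2$, and is attained at $X=(y,s,t)$. Rescale about $(y,0,t)$ by the length $1/(2\mathcal K(X))$. The rescaled solution satisfies the hypotheses of Claim \ref{Improve} when $\delta_3$ is small. But it has $\mathcal K=\frac12$ at a point of the core with $y=0$ and $t=0$, a contradiction. Hence $\mathcal K\le8$ in the core of $\mathcal C_{1/4}$. Now rescale by $\frac18$ and apply Claim \ref{Improve} once more.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Main} and \ref{Gauss}]
The hypothesis on $u(0,0)$ gives $|z(0,0)|\le C\delta_0$, and we use it only in this form. By Proposition \ref{GaussToFlat}, it is enough to prove Theorem \ref{Main}. Apply Corollary \ref{Lipschitz}. After reflecting $x_{n+1}$, and $F$ with it, we may assume that $e$ is a positive multiple of $e_{n+1}$. Then $h$ is defined on a cylinder of fixed size, and Proposition \ref{LipToSmooth} applies after rescaling. So all $\partial\partial^\gamma h$ and $D\partial^\gamma h$ are bounded on a fixed cylinder $\mathcal C_r$. For small $r_0$ and $\delta_0$, every level set that meets $P_{r_0}$ is the graph of $h(\cdot,s,\cdot)$ for some $|s|<r/2$. This proves the $C^k$ bounds.

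By \eqref{HodDiv} we now have $|\partial_s(\rho\,\cE_q(Dh))|\le C\rho$ in $\mathcal C_r$. Integrate from $s$ to the nearer of $\pm r$ and use \eqref{Profile}. This gives $|\cE_q(Dh)|\le C\e$ for $|s|\le r/2$, that is, $|F(\nabla z)-1|\le C\e$. Then $\partial_s\cE_q(Dh)=2a\,\cE_q(Dh)+O(1)$ is bounded. Since $\cE_{qq}>0$, so is $h_{ss}$. Thus $D^2h$ and $h_t$ are bounded, and hence so are $\nabla^2z$ and $z_t$.
\end{proof}

\section{Convergence up to the cut locus}\label{sec_Cut}

\begin{proof}[Proof of Theorem \ref{Cut}]
The solutions are defined in all of space, so Lemma \ref{Modica} applies with any $R$. Thus $F(\nabla z_j)\le1+\e_j^2$ for large $j$, locally in time, wherever $z_j$ is bounded. By \eqref{EnergyIneq}, the derivatives of $\Phi(z_j)$ tend to zero in $L^1_{loc}$ off $\Gamma$, so the limit phase is indeed locally constant there. For $(x,t)\in\mathcal U$ and $r<d(x,t)$, apply Lemma \ref{Clearing} with $\varphi=(1-\eta)(r-F^\circ(x-\cdot))$ on a short time interval around $t$. This gives
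\begin{align}\label{Lower}
\liminf_jz_j(X_j)\ge d(X)\qquad\text{whenever }X_j\to X\in\mathcal U .
\end{align}
Near a regular point, Remark \ref{RegularPoints} and Theorem \ref{Main} show that $\Gamma$ is a smooth flow separating the two phases, and that $z_j\to0$ uniformly on it. For $(x',t)$ in this part of $\Gamma$, the gradient bound gives
\begin{align}\label{Upper}
z_j(x,t)\le F^\circ(x-x')+o(1),
\end{align}
locally uniformly. By symmetry, corresponding bounds hold in the other phase.

We prove (i). Let $\nu$ be the unit normal of $\Gamma$ pointing into $\mathcal U$, and rotate so that $\nu(x_1,t_0)=e_{n+1}$. Choose $d(x_0,t_0)<\lambda<s_1<d(x_2,t_0)$. An interior point of a minimising segment has a unique nearest point and is not a focal point; see \cite{LN}. Since $\Gamma$ is closed, the inverse function theorem shows that
\begin{align*}
(x',s,t)\mapsto\big(x'+s\,DF(\nu(x',t)),\,t\big),\qquad(x',t)\in\Gamma,
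\end{align*}
is a diffeomorphism near $\{x_1\}\times[0,s_1]\times\{t_0\}$, and that $d=s$ there for $s>0$. We extend $d$ by $d=s$ for $s\le0$. Then $d$ is smooth and $F(\nabla d)=1$. In a thin convex neighbourhood of the segment we also have $\partial_{n+1}d>0$.

By \eqref{Lower} and \eqref{Upper}, $z_j\to d$ locally uniformly in this neighbourhood. Near $\Gamma$, the bound on $\nabla^2z_j$ gives $\nabla z_j\to\nabla d$. At a point $X\notin\Gamma$, apply Lemma \ref{TailGradient} on a small cylinder $P_r(X)$, with $e=\nabla d(X)$ and $\eta=Cr$. Its last hypothesis is vacuous there. So $\nabla z_j\to\nabla d$ locally uniformly in the whole neighbourhood.

Let $h_j$ and $h^\circ$ be the functions $h$ associated with $z_j$ and $d$. Then $N(Dh^\circ)=0$, and $f_j=h_j-h^\circ$ and $Df_j$ tend to zero locally uniformly. In the core all $\partial^\gamma f_j$ are bounded by Theorem \ref{Main}, so they tend to zero by interpolation. Regard the foot point $x'$ as a function of $(y,s,t)$, and put
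\begin{align*}
\chi=s_++K\big(s_-+|x'-x_1|^2+(t-t_0)^2\big).
\end{align*}
For large $K$ the set $\Omega_\lambda$ is compact. The vector $DN(Dh^\circ)=2(\partial_1F(\nu),\dots,\partial_nF(\nu),1)$ is tangent to the lines on which $x'$ and $t$ are constant. Hence $\sgn(s)DN(Dh^\circ)\cdot D\chi\ge2$. After a translation in time, Proposition \ref{AllOrders} applies for large $j$. It bounds all $\partial\partial^\gamma h_j$ and $D\partial^\gamma h_j$ near the point that corresponds to $(x_0,t_0)$. The normal is a smooth function of $\nabla_yh_j$, so (i) follows.

We prove (ii). Let $x_1'$ be the second nearest point. By \eqref{Lower} and \eqref{Upper}, $z_j(x_2,t_0)\to d(x_2,t_0)$. Suppose that the normals are uniformly Lipschitz near $x_2$. Then $\{z_j(\cdot,t_0)\ge z_j(x_2,t_0)\}$ contains a ball of fixed radius with $x_2$ on its boundary. By \eqref{Upper}, both $F^\circ(\cdot-x_1)$ and $F^\circ(\cdot-x_1')$ are at least $d(x_2,t_0)$ on a limit of these balls, with equality at $x_2$. So their gradients at $x_2$ point in the same direction. By strict convexity $x_1=x_1'$, a contradiction.
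\end{proof}

\section{Appendix}

\subsection*{A vanishing sphere}

Let $F(p)=|p|$, and start at time $-2$ from $g((2\sqrt n-|x|)/\e)$. The solution is radial and has non-positive discrepancy. Its energy converges to that of the sphere $|x|^2=-2nt$, and $u(0,t_\e)=0$ for some times $t_\e\to0$; see \cite{BK,Ilm}. After a shift in time, $u(0,0)=0$ and $\nabla u(0,0)=0$. Nevertheless,
\begin{align*}
\mu^\e(B_1\times(-1,1))\to\frac{(n+1)\omega_{n+1}}{n(n+2)}\le\frac43\omega_n,
\end{align*}
whereas one flat layer gives $2\omega_n$. So an unweighted energy bound alone does not imply regularity. By Ilmanen's monotonicity formula, the integral in \eqref{GaussHyp} is at most $\lambda(\mathbb S^n)+o(1)$. Thus Theorem \ref{Gauss} fails for $\Lambda>\lambda(\mathbb S^n)$.

\subsection*{Two annihilating layers}

Fix a small $\delta>0$. Let $U$ solve $U_t=U_{xx}-W'(U)/\e^2$ on $\R\times(0,\infty)$, with $U(x,0)=g((\delta-|x|)/\e)$. The initial value is the minimum of two steady states. So $U$ is even, it decreases in $|x|$ and in $t$, and its normalised energy is at most $2$. As $t\to\infty$ it tends to an even steady state of finite energy, which must be $-1$. Hence $U(0,T)=0$ for some $T$.

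We claim that $T>1$ for small $\e$. Let $\kappa=\delta^2/8$, and let $T'<T$ be a time at which $\Phi(z(0,T'))=1-\kappa$. The energy at that time is at least $2(1-\kappa)$, so $\int_0^{T'}\!\!\int\rho z_t^2\le2\kappa$. Suppose that $T'\le1$. Since $\int\rho\,dx\le4$, the integral $\int\Phi(z)\,dx$ has decreased by at most $\sqrt{8\kappa}=\delta$ from its initial value $2\delta+O(\e)$. But at time $T'$ we have $\Phi\le1-\kappa$, so $\Phi\le C_\kappa\e\rho$ and $\int\Phi(z)\,dx\le4C_\kappa\e$. This is a contradiction.

Now put $u(x,t)=U(x_{n+1}/F(\mp e_{n+1}),T+t)$ for $\pm x_{n+1}\ge0$. The flux vanishes on $\{x_{n+1}=0\}$, so $u$ solves \eqref{AC} in $P_1$. It satisfies \eqref{Mass} with $\tau=0$. For $|x|\ge2\delta$ the function $1+U$ is exponentially small, and so is its gradient. Hence the integral in \eqref{Height} is at most $C\delta^2+o(1)$. However, $u(0,0)=0$ and $\nabla u(0,0)=0$. So Theorem \ref{Main} fails at $\tau=0$.

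\end{document}
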